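\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\ld}{\lambda}
\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Metastability of the focusing $\Phi^4_2$-model]
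{The metastable focusing $\Phi^4_2$-measure and a doubly exponential lifespan for the focusing cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The focusing $\Phi^4_2$-measure is not normalizable for any coupling constant $\ld>0$, even with a cutoff on the Wick-ordered mass. We show that it nevertheless exists as a non-Gaussian metastable state of the focusing cubic Schr\"odinger equation on $\T^2$, for fixed small $\ld$ and with no ultraviolet regularization. This state is protected by a free energy barrier of height $B_\ld=C\exp(\|Q\|_{L^2}^2/(4\pi^3\ld))$, where $Q$ is the Townes soliton and $C$ is explicit. Up to time $e^{(1-o(1))B_\ld}$, which is doubly exponential in $1/\ld$, the state is almost invariant, and solutions with Gaussian free field data exist with high probability. The barrier is also exact for the Hamiltonian dynamics: the probability of crossing it in unit time is $e^{-(1+o(1))B_\ld}$.
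\end{abstract}

\maketitle

\section{Focusing Gibbs measures in two dimensions}\label{SEC:1}

This paper concerns the focusing Gibbs measure on $\T^2=(\R/2\pi\Z)^2$, whose formal expression is
\begin{align}\label{Gibbs}
d\rho(u)=Z^{-1}\exp\Big(\frac\ld2\int_{\T^2}\wick{|u|^4}\,dx\Big)d\mu(u),
\end{align}
and the equation which should preserve it, the focusing Wick-ordered cubic nonlinear Schr\"odinger equation (NLS):
\begin{align}\label{NLS}
i\partial_tu=(1-\Delta)u-\ld\,\wick{|u|^2u}.
\end{align}
Here $\ld>0$ and $\mu$ is the complex Gaussian free field. The coupling constant will be small but \emph{fixed}: it does not tend to $0$ when the regularization is removed.

We begin with the notation. The Lebesgue measure on $\T^2$ is normalized to have mass one. For $\kk\ge1$, let $\mu_\kk$ be the law on $H^{-1}(\T^2)$ of
\[
\sum_{n\in\Z^2}\frac{g_n}{(\kk+|n|^2)^{1/2}}e^{in\cdot x},
\]
where the $g_n$ are independent standard complex Gaussians ($\E|g_n|^2=1$), and put $\mu=\mu_1$. The letters $N,L,J$ stand for dyadic integers. Let $\pi_N$ be the projection onto the frequencies $\jb n=(1+|n|^2)^{1/2}\le N$, and set $u_N=\pi_Nu$ and $\sigma_N=\sum_{\jb n\le N}\jb n^{-2}$. The Wick powers are
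\begin{align}\label{Wick}
\wick{u_N^j\bar u_N^k}=\sum_{i=0}^{\min(j,k)}(-\sigma_N)^i\,i!\binom ji\binom ki u_N^{j-i}\bar u_N^{k-i}.
\end{align}
The renormalized mass, potential energy and nonlinearity are
\[
M_N(u)=\int_{\T^2}\wick{|u_N|^2}\,dx,\qquad
V_N(u)=\frac\ld2\int_{\T^2}\wick{|u_N|^4}\,dx,\qquad
F_N(u)=\pi_N\big(\wick{|u_N|^2u_N}\big).
\]
Under $\mu$ they converge as $N\to\infty$ (Lemma~\ref{LEM:Wick}), and we call the limits $M$, $V$ and $F(u)=\wick{|u|^2u}$. Given $K\in\R$, consider the $\sigma$-finite measure
\[
d\Gamma=\ind_{\{M\le K\}}e^{V}d\mu .
\]

Brydges and Slade \cite{BS} discovered that a mass cutoff does not make \eqref{Gibbs} normalizable for any $\ld>0$; see \cite{OST} for the frequency truncation. They asked what happens if $\ld=\ld_N\to0$. Greco, Oh, Tao and Tolomeo \cite{GOTT} found a threshold at $\ld_N\sim(K_N+\log N)^{-1}$. Below it only the Gaussian measure (with the mass cutoff) survives, and above it the partition function diverges. Thus neither regime supplies an interacting equilibrium state. Bourgain's globalization argument \cite{BO94,BO96} is then unavailable and, to our knowledge, solutions of \eqref{NLS} with data distributed by $\mu$ have been controlled only through the local theory.

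We show that an interacting state does exist, as a metastable state, and that it controls \eqref{NLS} for very long times. Let $Q$ be the positive radial $H^1$-solution of $\Delta Q-Q+Q^3=0$ on $\R^2$, and let $\gamma=\lim_{N\to\infty}(\sigma_N-2\pi\log N)$. Define
\begin{align}\label{param}
m_\ld=\frac{\|Q\|_{L^2(\R^2)}^2}{4\pi^2\ld},\qquad
\kk_\ld=\exp\Big(\frac{m_\ld-K-\gamma}{\pi}\Big),\qquad
B_\ld=\pi\kk_\ld,\qquad v_\ld=m_\ld\kk_\ld ,
\end{align}
where the norm of $Q$ is taken with the usual Lebesgue measure. Finally, put
\[
f(a)=a(1-\log a).
\]
This function is concave and positive on $(0,e)$, and its maximum is $f(1)=1$. Our first result says that the free energy, as a function of $V$, has a barrier of height $B_\ld$ at $V=v_\ld$.

\begin{theorem}\label{THM:1}
Fix $K\in\R$. The following statements hold as $\ld\to0$.

\smallskip\noindent
\textup{(i) (free energy barrier).} For $0<a_1<a_2<\infty$,
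\[
\log\Gamma\big(a_1v_\ld\le V\le a_2v_\ld\big)=-\big(\min\{f(a_1),f(a_2)\}+o(1)\big)B_\ld .
\]

\noindent
\textup{(ii) (metastable state).} We have $Z_\ld:=\Gamma(V\le v_\ld)\to\mu(M\le K)>0$. The probability measure
\begin{align}\label{rho}
d\rho_\ld=Z_\ld^{-1}\ind_{\{M\le K,\ V\le v_\ld\}}e^Vd\mu
\end{align}
satisfies $\|\rho_\ld-\mu(\,\cdot\,|\,M\le K)\|_{\rm TV}=c_K\ld+O(\ld^2)$ with $c_K>0$. Replacing $v_\ld$ by $av_\ld$, $0<a<e$, in the definition of $\rho_\ld$ changes it by at most $e^{-(f(a)+o(1))B_\ld}$ in total variation.
\end{theorem}

So $\rho_\ld$ feels the interaction at first order in $\ld$, while its dependence on the auxiliary cutoff is doubly exponentially small.

We turn to the dynamics. Let $\Phi_N^t$ be the global flow on $H^{-1}(\T^2)$ of the truncated equation $i\partial_tu=(1-\Delta)u-\ld F_N(u)$, and put
\[
V^*_{T,N}(u)=\sup_{|t|\le T}V_N(\Phi_N^tu).
\]
Solutions of \eqref{NLS} are understood as limits of the truncated solutions, with no passage to a subsequence. They persist as long as the potential energy stays bounded above.

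\begin{proposition}\label{PROP:flow}
Let $0<\ld\le1$ and $T>0$. As $N\to\infty$, $V^*_{T,N}$ converges in $\mu$-measure to a limit $V_T^*\in(-\infty,\infty]$. On $\{V^*_T<\infty\}$, the paths $\Phi_N^tu$ converge in $\mu$-measure in $C([-T,T];H^{-1})$ to a solution $\Phi^tu$ of \eqref{NLS}. On this set, $t\mapsto V(\Phi^tu)$ has a continuous version, whose maximum over $[-T,T]$ is $V_T^*(u)$.
\end{proposition}

We call $T_*(u)=\sup\{T\in\mathbb Q_+:V^*_T(u)<\infty\}$ the lifespan. Here is our main result.

\begin{theorem}\label{THM:2}
Fix $K\in\R$, and let $\ld>0$ be sufficiently small.

\smallskip\noindent
\textup{(i) (doubly exponential lifespan).} For every $T\ge1$,
\begin{align}\label{life}
\mu\big(M\le K,\ V_T^*\ge v_\ld\big)+\rho_\ld\big(V_T^*\ge v_\ld\big)\le T\exp\big(-B_\ld+B_\ld^{2/3}\big).
\end{align}
Consequently, for each $\eta>0$, with $\mu$-probability tending to $1$ as $\ld\to0$,
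\begin{align}\label{life2}
T_*(u)\ge\exp\bigg((1-\eta)\,\pi\exp\Big(\frac{\|Q\|_{L^2(\R^2)}^2}{4\pi^3\ld}-\frac{M(u)+\gamma}\pi\Big)\bigg).
\end{align}

\noindent
\textup{(ii) (almost invariance).} For $T\ge1$ and $|t|\le T$,
\[
\big\|\rho_\ld-(\Phi^t)_*\big(\ind_{\{V_T^*<v_\ld\}}\rho_\ld\big)\big\|_{\rm TV}\le T\exp\big(-B_\ld+B_\ld^{2/3}\big).
\]

\noindent
\textup{(iii) (sharpness).} Given $A\ge1$, there is $C=C(A,K)$ such that, if $\ld$ is also small in terms of $A$,
\begin{align}\label{sharp}
\min\Big\{\mu\big(M\le K,\ V_1^*\ge Av_\ld\big),\ \rho_\ld\big(V_1^*\ge Av_\ld\big)\Big\}\ge\exp\big(-(1+C\ld^{1/2})B_\ld\big).
\end{align}
In particular, for every $A\ge1$, both probabilities in \eqref{sharp} equal $e^{-(1+o(1))B_\ld}$.
\end{theorem}

Part (iii) is an Arrhenius law for a Hamiltonian equation with no noise. The exponent does not depend on $A$: once the barrier has been paid for, focusing by any further fixed factor costs nothing at leading order. This is a dynamical effect. At time zero, the event $\{M\le K,\ V\ge v_\ld\}$ has $\mu$-probability at most $e^{-v_\ld}$ (Proposition~\ref{PROP:tail}), and $v_\ld/B_\ld\to\infty$.

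The statistical mechanics of the focusing NLS goes back to Lebowitz, Rose and Speer \cite{LRS}. In one dimension a mass cutoff is enough, up to a sharp threshold in the quintic case \cite{BO94,OSoT}. Divergence rates of focusing partition functions are computed in \cite{GLLOW}, and \cite{GW} extends \cite{GOTT} to harmonic traps. On the deterministic side, Herr and Kwak \cite{HK} proved global well-posedness of the focusing cubic NLS in $H^s(\T^2)$, $s>0$, below the ground state mass, which is $m_\ld$ in our units. Our data have infinite mass, however small $\ld$ is. Large deviations for extreme waves of the one-dimensional cubic NLS with smooth random data are studied in \cite{GGKS}. Blow-up on $\R^2$ under rough random perturbations is constructed in \cite{FM}.

Several ideas in the proof have a history. Penrose and Lebowitz \cite{PL} defined metastable states as restricted Gibbs ensembles and bounded their decay by a flux through the boundary. In the form of transition state theory, this idea was applied to double-well wave equations in \cite{NV,BL}, where a true Gibbs probability measure is available. Gaussian isoperimetry is a classical route to tail bounds for Wiener chaoses \cite{Ledoux,FO}. Lowering the mass of the background field in order to pay for a concentrated profile is the mechanism behind non-normalizability in \cite{BS,OST}.

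This last mechanism also explains \eqref{param}. Passing from $\mu$ to $\mu_\kk$ lowers $M$ by about $\pi\log\kk+\gamma$, at an entropy cost of about $\pi\kk$. Under the constraint $M\le K$, there is room for a soliton of mass $m_\ld$ when $\kk\ge\kk_\ld$. Section~\ref{SEC:3} shows that no cheaper configuration exists. Section~\ref{SEC:4} turns this into a flux bound which is uniform in $N$. In Section~\ref{SEC:5} we follow a pseudo-conformal solution through the rough background. There, invariance of the measure takes the place of the missing $H^1$-bound.

\begin{remark}
(i) The bound \eqref{life} comes from an estimate which holds for every truncation $N$ (Proposition~\ref{PROP:flux}). For fixed $K$, it therefore also applies to the weakly interacting model of \cite{BS,GOTT} with $\ld_N\to0$ arbitrarily slowly, including the regime where its partition function diverges.

(ii) We do not prove that solutions which cross the barrier go on to form a singularity. Nor do we prove an upper bound on the lifespan of a typical solution. The sharpness in Theorem~\ref{THM:2}\,(iii) concerns the crossing probability in unit time.
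\end{remark}

\section{Preliminary lemmas}\label{SEC:2}

Throughout, $\eps=\frac1{100}$ and $0<\ld\le1$. Constants may depend on $K$ but, unless stated otherwise, not on $\ld$, $\kk$ or the truncations. For small $\ld$ we have $\log\kk_\ld\sim m_\ld\sim\ld^{-1}$, so every fixed power of $\ld$ is $\kk_\ld^{o(1)}$. We write
\[
\|h\|_{H_\kk}^2=\|\nabla h\|_{L^2}^2+\kk\|h\|_{L^2}^2,\qquad \CC^{-\eps}=B^{-\eps}_{\infty,\infty}(\T^2).
\]

\subsection{Deterministic estimates}

\begin{lemma}\label{LEM:sum}
Let $\ell(\kk)=\sum_{n\in\Z^2}\big(\frac1{1+|n|^2}-\frac1{\kk+|n|^2}\big)$. For $\kk\ge1$,
\[
\ell(\kk)=\pi\log\kk+\gamma+O(\kk^{-1/2}),\qquad
\int_1^\kk\ell=\kk(\pi\log\kk+\gamma-\pi)+O(\kk^{1/2}).
\]
\end{lemma}

\begin{proof}
Compare each term of the following sum with the integral over a unit square. As $N\to\infty$, we get
\[
\sum_{\jb n\le N}\frac1{\kk+|n|^2}=\pi\log\frac{N^2}\kk+c(\kk)+o(1),\qquad
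|c(\kk)|\les\int_{\R^2}\frac{d\xi}{(\kk+|\xi|^2)^{3/2}}\les\kk^{-1/2}.
\]
Since $c(1)=\gamma$, this gives the first formula. The second follows by integration.
\end{proof}

Recall that $Q$ and its derivatives decay exponentially, and that on $\R^2$
\begin{align}\label{Poh}
\|\nabla Q\|_{L^2}^2=\|Q\|_{L^2}^2=\tfrac12\|Q\|_{L^4}^4 .
\end{align}
We fix a smooth function $0\le\chi\le1$, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. We use it to transplant functions from $\R^2$ to $\T^2$.

\begin{lemma}\label{LEM:GN}
For $\kk\ge1$ and $h\in H^1(\T^2)$,
\[
\frac\ld2\|h\|_{L^4}^4\le\frac{(1+C/\kk)^2}{4\kk m_\ld}\|h\|_{H_\kk}^4 .
\]
\end{lemma}

\begin{proof}
On $\R^2$ with the measure $(2\pi)^{-2}dx$, Weinstein's sharp inequality \cite{W} reads
\[
\tfrac\ld2\|g\|_{L^4}^4\le m_\ld^{-1}\|g\|_{L^2}^2\|\nabla g\|_{L^2}^2\le(4\kk m_\ld)^{-1}\|g\|_{H_\kk}^4 .
\]
Take finitely many smooth real functions $\chi_j$ on $\T^2$, each supported in a small disc, with $\sum\chi_j^2=1$. Apply the inequality to each $\chi_jh$, and use
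\[
\|h\|_{L^4}^2\le\sum_j\|\chi_jh\|_{L^4}^2,\qquad
\sum_j\|\chi_jh\|_{H_\kk}^2=\|h\|_{H_\kk}^2+\int\sum_j|\nabla\chi_j|^2|h|^2dx\le\Big(1+\frac C\kk\Big)\|h\|_{H_\kk}^2.\qedhere
\]
\end{proof}

We also use the inequalities
\begin{align}
\|g\|_{L^4}^2&\les\|g\|_{L^2}\|g\|_{H^1},\label{Lady}\\
\Big|\int_{\T^2}Xg\,dx\Big|&\les\|X\|_{\CC^{-\eps}}\|g\|_{L^1}^{1-\eps}\|g\|_{W^{1,1}}^\eps .\label{dual}
\end{align}
The second holds because the Littlewood--Paley piece of $g$ at frequency $J$ has $L^1$-norm $\les\min(\|g\|_{L^1},J^{-1}\|g\|_{W^{1,1}})$.

\subsection{Tools from Gaussian analysis}

If $P$ is a polynomial of degree at most $k$ in Gaussian variables, the Wiener chaos estimate \cite[Theorem I.22]{Simon} gives, for $p\ge2$ and $t>0$,
\begin{align}\label{hyp}
\|P\|_{L^p}\le p^{k/2}\|P\|_{L^2},\qquad \PP\big(|P|>t\|P\|_{L^2}\big)\le C_k\exp(-c_kt^{2/k}).
\end{align}
Wick powers are always formed with $\sigma_N$ as in \eqref{Wick}, even under $\mu_\kk$. Put
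\[
[u]_N=\max_{0\le j,k\le2}\|\wick{u_N^j\bar u_N^k}\|_{\CC^{-\eps}}.
\]

\begin{lemma}\label{LEM:Wick}
Let $1\le p<\infty$.

\noindent\textup{(i)} $M_N$ and $V_N$ converge $\mu$-almost surely and in $L^p(\mu)$, and $F_N$ converges in $L^p(\mu;H^{-1})$. Moreover, $\|V_N-V_L\|_{L^p(\mu)}\les_pL^{-1/2}$ for $N\ge L$.

\noindent\textup{(ii)} $\|[u]_N\|_{L^p(\mu_\kk)}\les_p(1+\log\kk)^2$, uniformly in $N$ and $\kk\ge1$.
\end{lemma}

\begin{proof}
Part (i) is standard; see \cite{OTh}. For (ii), let $C_{N,\kk}(x-y)$ be the covariance of $u_N$ under $\mu_\kk$. First form the Wick powers with $C_{N,\kk}(0)$ in place of $\sigma_N$. Their two-point functions are $j!k!\,C_{N,\kk}^{j+k}$. The Fourier coefficients of these functions decrease in $\kk$ and are $\les\jb n^{-2}\log^3(2+|n|)$. By \eqref{hyp} and the Besov embedding, these Wick powers are bounded in $L^p(\mu_\kk;\CC^{-\eps})$, uniformly in $N$ and $\kk$. The powers \eqref{Wick} are linear combinations of them. The coefficients are polynomials of degree at most $2$ in $\sigma_N-C_{N,\kk}(0)\in[0,\ell(\kk)]$.
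\end{proof}

We fix an absolute constant $C_0$ so large that the set
\[
G_{\kk,N}=\{u:[u]_N\le C_0(1+\log\kk)^2\}
\]
satisfies $\mu_\kk(G_{\kk,N})\ge\frac9{10}$ for all $\kk$ and $N$. Under $\mu_\kk$, the density of $u_N$ is proportional to $\exp(-\|u_N\|_{H_\kk}^2)$. The Gaussian isoperimetric inequality \cite{Borell} therefore takes the following form.

\begin{lemma}\label{LEM:Borell}
Let $G$ be a closed set which depends only on $u_N$, with $\mu_\kk(G)\ge\frac12$. Put
\[
d_G(u)=\min\{\|h\|_{H_\kk}:h=\pi_Nh,\ u-h\in G\}.
\]
Then $\mu_\kk(d_G\ge r)\le e^{-r^2}$ for all $r\ge0$.
\end{lemma}

The next lemma says that a background in $G_{\kk,N}$ contributes only lower order terms.

\begin{lemma}\label{LEM:exp}
Let $y\in G_{\kk,N}$, $h=\pi_Nh$ and $s=1+\kk^{-1/2}\|h\|_{H_\kk}$. Then, for $L\le N$,
\begin{align}
\big|V_N(y+h)-\tfrac\ld2\|h\|_{L^4}^4\big|&\les\ld\kk^{\frac12+\eps}s^3,\label{exp1}\\
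\big\|\pi_L\big(F_N(y+h)-|h|^2h\big)\big\|_{L^2}&\les L^\eps\kk^{\frac12+\eps}s^2.\label{exp2}
\end{align}
\end{lemma}

\begin{proof}
We have $\|h\|_{L^2}\le s$, $\|\nabla h\|_{L^2}\le\kk^{1/2}s$ and, by Lemma~\ref{LEM:GN}, $\|h\|_{L^4}^2\les\kk^{1/2}s^2$. By the binomial formula for Wick powers, the difference in \eqref{exp1} is $\ld$ times a linear combination of integrals $\int Xg\,dx$. Here $X$ is one of the Wick powers in $[y]_N$, and $g$ is a monomial of degree at most $3$ in $h,\bar h$. Since $\|g\|_{L^1}\les\kk^{1/2}s^3$ and $\|g\|_{W^{1,1}}\les\kk s^3$, the bound \eqref{exp1} follows from \eqref{dual}.

For \eqref{exp2}, test against $\varphi=\pi_L\varphi$ with $\|\varphi\|_{L^2}=1$, so that $\|\varphi\|_{L^\infty}+\|\nabla\varphi\|_{L^2}\les L$. We obtain integrals $\int Xg\varphi\,dx$ with $g$ of degree at most $2$. Now $\|g\|_{L^2}+\|\nabla g\|_{L^1}\les\kk^{1/2}s^2$. Hence $\|g\varphi\|_{L^1}\les\kk^{1/2}s^2$ and $\|g\varphi\|_{W^{1,1}}\les L\kk^{1/2}s^2$, and \eqref{dual} applies again.
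\end{proof}

\subsection{Changes of measure}

Multiplying the densities of the individual Fourier modes gives
\begin{align}\label{tilt}
d\mu=\exp\Big((\kk-1)M+\int_1^\kk\ell\Big)d\mu_\kk .
\end{align}
Under $\mu_\kk$, the variable $M$ has mean $-\ell(\kk)$ and variance $\sum_n(\kk+|n|^2)^{-2}\les\kk^{-1}$. Taking $\kk$ large, we see that $\mu(M\le K)>0$ for every $K\in\R$. Both of our lower bounds rest on the following lemma.

\begin{lemma}\label{LEM:lower}
There is an absolute constant $C_1$ with the following property. Let $Y$ have law $\mu_\kk$, and let $q\in C^\infty(\T^2)$ satisfy
\begin{align}\label{room}
\|q\|_{L^2}^2-\ell(\kk)+C_1(1+\|q\|_{L^2})\kk^{-1/2}\le K.
\end{align}
If $\PP(Y+q\in E)\ge\frac12$, then
\[
\mu\big(E\cap\{M\le K\}\big)\ge\exp\Big(-\pi\kk-\|q\|_{H^1}^2-C_1\big(\kk^{1/2}+\|q\|_{H^1}\big)\Big).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $Y+q$. We have $M(Y+q)=M(Y)+2\Re\jb{Y,q}_{L^2}+\|q\|_{L^2}^2$. By the Cameron--Martin formula,
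\begin{align}\label{CM}
\log\frac{d\nu}{d\mu_\kk}(Y+q)=\|q\|_{H_\kk}^2+2\Re\jb{Y,q}_{H_\kk}.
\end{align}
Together with \eqref{tilt} and Lemma~\ref{LEM:sum}, these identities give
\[
\log\frac{d\nu}{d\mu}(Y+q)=\|q\|_{H^1}^2+2\Re\jb{Y,q}_{H^1}-(\kk-1)\big(M(Y)+\ell(\kk)\big)+\pi\kk+O(\kk^{1/2}).
\]
The centered variables $M(Y)+\ell(\kk)$, $\jb{Y,q}_{L^2}$ and $\jb{Y,q}_{H^1}$ have standard deviations $\les\kk^{-1/2}$, $\kk^{-1/2}\|q\|_{L^2}$ and $\|q\|_{H^1}$, respectively. By Chebyshev's inequality, there is a set of $\nu$-measure at least $\frac34$ on which $M\le K$ and
\[
\log\frac{d\nu}{d\mu}\le\pi\kk+\|q\|_{H^1}^2+C(\kk^{1/2}+\|q\|_{H^1}).
\]
Its intersection with $E$ has $\nu$-measure at least $\frac14$, and the claim follows.
\end{proof}

\section{The static problem: free energy barrier}\label{SEC:3}

This section contains the proof of Theorem~\ref{THM:1}. The main step is a tail bound for the potential energy. Its leading term cancels the Gibbs weight exactly, and its second term is the barrier.

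\begin{proposition}\label{PROP:tail}
For small $\ld$, all $N$ and all $v>m_\ld$,
\[
\mu\big(M\le K,\ V_N\ge v\big)\le\exp\Big(-v-B_\ld f(v/v_\ld)+Cv^{\frac12+\eps}+Cm_\ld\Big).
\]
The same bound holds with $V$ in place of $V_N$.
\end{proposition}

\begin{proof}
Take $\kk=v/m_\ld$ and $G=G_{\kk,N}$. Suppose that $V_N(u)\ge v$, and put $r=d_G(u)$. We claim that
\begin{align}\label{T1}
r^2\ge2v-Cv^{\frac12+\eps}-Cm_\ld .
\end{align}
We may assume that $r^2\le2v$. Write $u=y+h$ with $y\in G$, $h=\pi_Nh$ and $\|h\|_{H_\kk}=r$. In Lemma~\ref{LEM:exp} we then have $s\les m_\ld^{1/2}$, so the right-hand side of \eqref{exp1} is $\les v^{\frac12+\eps}$. By Lemma~\ref{LEM:GN},
\[
v-Cv^{\frac12+\eps}\le\frac\ld2\|h\|_{L^4}^4\le\Big(1+\frac{Cm_\ld}v\Big)^2\frac{r^4}{4v},
\]
which implies \eqref{T1}. By Lemma~\ref{LEM:Borell},
\[
\mu_\kk(V_N\ge v)\le\exp\big(-2v+Cv^{\frac12+\eps}+Cm_\ld\big).
\]
On the other hand, $K+\gamma=m_\ld-\pi\log\kk_\ld$ and $\kk/\kk_\ld=v/v_\ld$. Thus \eqref{tilt} and Lemma~\ref{LEM:sum} show that, on $\{M\le K\}$,
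\[
\log\frac{d\mu}{d\mu_\kk}\le\kk(K+\gamma+\pi\log\kk-\pi)+C\kk^{1/2}=v-B_\ld f(v/v_\ld)+C\kk^{1/2}.
\]
The last two displays prove the bound for $V_N$. For $V$, apply it at a level $v'<v$, use Fatou's lemma, and let $v'\uparrow v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}\,\textup{(i)}]
For the upper bound, cover $[a_1v_\ld,a_2v_\ld]$ by $O(v_\ld)$ unit intervals and apply Proposition~\ref{PROP:tail} to each. The errors are $O(v_\ld^{\frac12+\eps})=o(B_\ld)$. By concavity, the minimum of $f$ on $[a_1,a_2]$ is attained at an endpoint.

For the lower bound, fix $a\in(a_1,a_2)$ and $\eta>0$. Put
\[
\kk=a\kk_\ld,\qquad\alpha=1+\frac{\pi\log a-\eta}{m_\ld},\qquad\omega=\frac{\kk}{\alpha^2},\qquad
q(x)=\sqrt{\frac{\alpha\omega}\ld}\,\chi(x)Q(\sqrt\omega\,x).
\]
By \eqref{Poh} and the decay of $Q$,
\begin{gather*}
\|q\|_{L^2}^2=\alpha m_\ld+o(1),\qquad \tfrac\ld2\|q\|_{L^4}^4=av_\ld+o(1),\\
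\|q\|_{H^1}^2=\alpha^{-1}av_\ld+O(m_\ld)=av_\ld-\kk(\pi\log a-\eta)+o(\kk).
\end{gather*}
Lemma~\ref{LEM:sum} gives $\|q\|_{L^2}^2-\ell(\kk)=K-\eta+o(1)$, so \eqref{room} holds. Let $E=\{|V-av_\ld|\le B_\ld^{2/3}\}$. Apply \eqref{exp1} with $y=Y$ and $h=q_N$, and let $N\to\infty$. This shows that $\PP(Y+q\in E)\ge\frac9{10}$. By Lemma~\ref{LEM:lower},
\[
\log\Gamma(E)\ge av_\ld-\pi\kk-\|q\|_{H^1}^2-o(B_\ld)=-B_\ld f(a)-\eta\kk-o(B_\ld).
\]
Since $E\subset\{a_1v_\ld\le V\le a_2v_\ld\}$ for small $\ld$, and $a$ and $\eta$ are arbitrary, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:1}\,\textup{(ii)}]
We first show that
\begin{align}\label{T2}
\mu(M\le K,\ V\ge v)\les e^{-5v/4}\qquad\text{for }1\le v\le\kk_\ld^{1/2}.
\end{align}
Note that
\begin{align}\label{T3}
B_\ld f(v/v_\ld)=\frac{\pi v}{m_\ld}\Big(1+\log\frac{v_\ld}v\Big).
\end{align}
This is at least $v/3$ when $v\le\kk_\ld^{1/2}$ and $\ld$ is small. So Proposition~\ref{PROP:tail} gives \eqref{T2} for $v\ge C_2m_\ld$, where $C_2$ is a large constant.

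Let $1\le v\le C_2m_\ld$. Take $\kk$ large and independent of $\ld$, and let $G=G_{\kk,N}$. Lemmas~\ref{LEM:GN} and~\ref{LEM:exp} give $V_N\le C\ld(\kk+\kk^{-1}d_G^4)$ with an absolute constant $C$. For small $\ld$, the inequality $V_N\ge v/2$ therefore forces $d_G^4\gtrsim\kk v/\ld\gtrsim\kk v^2/C_2$. If $\kk$ is large enough, it forces $d_G^2\ge2v$. By \eqref{tilt}, the density $d\mu/d\mu_\kk$ is bounded on $\{M\le K\}$. Lemma~\ref{LEM:Borell} and Fatou's lemma now complete the proof of \eqref{T2}.

By \eqref{T2}, the function $\ind_{\{M\le K,\,V\le\kk_\ld^{1/2}\}}e^V$ is bounded in $L^{6/5}(\mu)$, uniformly in small $\ld$. For $\kk_\ld^{1/2}\le v\le v_\ld$, the quantity \eqref{T3} is at least $\pi v/m_\ld$, which dominates the errors in Proposition~\ref{PROP:tail}. Hence
\[
\Gamma(\kk_\ld^{1/2}\le V\le v_\ld)\les v_\ld\exp(-\kk_\ld^{1/2}/m_\ld)\les\ld^2 .
\]
Write $V=\ld U$. Then $U$ does not depend on $\ld$ and has moments of all orders. From $|e^V-1-V|\le V^2(1+e^V)$ and H\"older's inequality, we obtain
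\[
\big\|\ind_{\{M\le K,\,V\le v_\ld\}}e^V-\ind_{\{M\le K\}}(1+\ld U)\big\|_{L^1(\mu)}\les\ld^2.
\]
This gives the limit of $Z_\ld$ and the expansion in total variation. The constant $c_K$ is the mean absolute deviation of $U$ under $\mu(\,\cdot\,|\,M\le K)$. Given the other Fourier modes, $U$ is a polynomial in the zero mode with leading term $\frac12|\widehat u(0)|^4$. So its law has no atoms, and $c_K>0$. The last assertion follows from Part (i), applied to the interval with endpoints $a$ and $1$.
\end{proof}

\section{Below the barrier: metastability}\label{SEC:4}

Here we prove Proposition~\ref{PROP:flow} and Theorem~\ref{THM:2}\,(i), (ii). On the range of $\pi_N$, the flow $\Phi_N^t$ is Hamiltonian and conserves $\|u_N\|_{H^1}^2-V_N(u)$ and $\|u_N\|_{L^2}$. It rotates each of the remaining modes. Hence it conserves $M$. By Liouville's theorem, it preserves the measures
\begin{align}\label{inv}
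e^{V_N}d\mu_\kk\quad(\kk\ge1)\qquad\text{and}\qquad d\Gamma_N=\ind_{\{M\le K\}}e^{V_N}d\mu .
\end{align}

\subsection{Flux across the barrier}

Write $\LL_NP=\frac d{dt}P\circ\Phi_N^t|_{t=0}$. We have no bound on $\LL_NV_N$ which is uniform in $N$, so we do not estimate the flux through a level set of $V_N$. Instead, we replace the high frequency part of $V_N$ by
\[
S_{L,N}=\sum_{L\le J<N}J^4\,(V_{2J}-V_J)^{16},
\]
where an empty sum is zero.

\begin{lemma}\label{LEM:S}
Uniformly in $L$, $N$ and $\ld\le1$, we have $|V_N-V_{L\wedge N}|\les L^{-1/4}S_{L,N}^{1/16}$ and
\[
\|S_{L,N}\|_{L^2(\mu)}\les L^{-4},\qquad\|\LL_NS_{L,N}\|_{L^2(\mu)}\les L^{-1/2},\qquad\|\LL_NV_{L\wedge N}\|_{L^2(\mu)}\les L^3 .
\]
\end{lemma}

\begin{proof}
For the first bound, sum the inequalities $|V_{2J}-V_J|\le J^{-1/4}S_{L,N}^{1/16}$. The second follows from Lemma~\ref{LEM:Wick}\,(i). For $J\le N$,
\[
\LL_NV_J=2\ld\Re\big\langle F_J(u),\,-i(1-\Delta)u_N+i\ld F_N(u)\big\rangle_{L^2}.
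\]
Since $\|F_J\|_{H^{5/2}}\le J^3\|F_J\|_{H^{-1/2}}$ and $\CC^{-\eps}\subset H^{-1/2}$, we get $|\LL_NV_J|\les J^3[u]_J[u]_N$. Thus $\|\LL_NV_J\|_{L^p(\mu)}\les_pJ^3$, which gives the last bound. By the chain rule and H\"older's inequality, the $J$th term of $\LL_NS_{L,N}$ has $L^2(\mu)$-norm $\les J^4J^{-15/2}J^3=J^{-1/2}$.
\end{proof}

\begin{proposition}\label{PROP:flux}
For small $\ld$, all $N$ and all $T\ge1$,
\[
\mu\big(M\le K,\ V^*_{T,N}\ge v_\ld-1\big)+\Gamma_N\big(V_N\le v_\ld+1,\ V^*_{T,N}\ge v_\ld-1\big)\le T\exp\big(-B_\ld+B_\ld^{3/5}\big).
\]
\end{proposition}

\begin{proof}
Write $v=v_\ld$, and choose $L\sim v^{16}$. Put $S=S_{L,N}$ and $\xi=V_{L\wedge N}+S$. By Lemma~\ref{LEM:S}, $|V_N-V_{L\wedge N}|\le1+S$, and hence
\begin{align}\label{F1}
V_N-1\le\xi\le V_N+1+2S.
\end{align}
The polynomial $S$ has degree at most $64$. So \eqref{hyp} gives $\mu(S>1)\le C\exp(-cL^{1/8})\le Ce^{-c'v^2}$. Consider the set
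\[
\mathcal B=\{M\le K\}\cap\big(\{\xi\ge v-3\}\cup\{S>1\}\big).
\]
On $\{\xi\ge v-3,\ S\le1\}$ we have $V_N\ge v-6$. Therefore, by Proposition~\ref{PROP:tail},
\[
\mu(\mathcal B)\le\dl:=\exp\big(-v-B_\ld+Cv^{\frac12+\eps}\big).
\]

Let $E=\{M\le K,\ V^*_{T,N}\ge v-1\}\setminus\mathcal B$. If $u\in E$, the $C^1$-function $t\mapsto\xi(\Phi_N^tu)$ starts below $v-3$. By \eqref{F1}, it reaches $v-2$ somewhere in $[-T,T]$. Thus
\[
1\le\int_{-T}^T\big(\ind_{\{v-3\le\xi\le v-2\}}|\LL_N\xi|\big)(\Phi_N^tu)\,dt .
\]
Integrate this inequality against the invariant measure $\Gamma_N$. By \eqref{F1}, $e^{V_N}\le e^v$ on $\{\xi\le v-2\}$. H\"older's inequality with exponent $v$ then gives
\[
\Gamma_N(E)\le2Te^v\int_{\mathcal B}|\LL_N\xi|\,d\mu\le2Te^v\|\LL_N\xi\|_{L^v(\mu)}\,\dl^{1-1/v}\les Tv^{81}e^v\dl .
\]
In the last step we used $\dl^{-1/v}\le e^2$ and $\|\LL_N\xi\|_{L^v(\mu)}\les v^{33}L^3$. The latter follows from Lemma~\ref{LEM:S} and \eqref{hyp}, since $\LL_N\xi$ has degree at most $66$.

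Next, $|z|^4-4\sigma|z|^2+2\sigma^2\ge-2\sigma^2$. On $E$ we thus have $V_N\ge-\ld\sigma_L^2-2\ge-C(\log v)^2$, so that $\mu(E)\le e^{C(\log v)^2}\Gamma_N(E)$. Finally, $\Gamma_N(\mathcal B\cap\{V_N\le v+1\})\le e^{v+1}\dl$. We add these bounds and note that $v^{\frac12+\eps}=o(B_\ld^{3/5})$.
\end{proof}

\subsection{Removing the truncation}

We need one result from the dispersive theory.

\begin{lemma}[Bourgain \cite{BO96}]\label{LEM:LWP}
Let $0<\ld\le1$. There are $C,c>0$ such that, for every small $\dl>0$, there is a Borel set $\Sigma_\dl$ with $\mu(\Sigma_\dl^c)\le Ce^{-\dl^{-c}}$ on which $\Phi_N^tu$ converges in $C([-\dl,\dl];H^{-1})$ as $N\to\infty$.
\end{lemma}

This formulation is \cite[Theorem 1.1]{DNY} with $(d,p,s)=(2,3,0)$, up to the phase $e^{-it}$. It is stated there for the defocusing equation. The local theory is not affected by the sign of the nonlinearity or by the factor $\ld$; see \cite[Remark 1.2]{DNY}, and see \cite{OW} for the underlying multilinear estimates.

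\begin{proof}[Proof of Proposition~\ref{PROP:flow}]
Fix a level $v>0$. Let $I_N(u)$ be the set of $t\in[-T,T]$ such that $V_N(\Phi_N^{t'}u)\le v$ for all $|t'|\le|t|$. It is a closed symmetric interval, possibly empty. By \eqref{inv}, for $R>0$, $|t|\le T$ and any Borel function $g\ge0$,
\begin{align}\label{dom}
\int\ind_{\{V_N(u)\ge-R,\ t\in I_N(u)\}}\,g(\Phi_N^tu)\,d\mu\le e^R\int\ind_{\{V_N\le v\}}\,g\,e^{V_N}d\mu\le e^{R+v}\int g\,d\mu .
\end{align}
Moreover, $\sup_N\mu(V_N<-R)\to0$ as $R\to\infty$.

\smallskip\noindent
$\bullet$ {\bf Step 1:} Convergence of the stopped paths.

Let $\dl$ be small. By Lemma~\ref{LEM:LWP}, Egorov's theorem and inner regularity, there is a compact set $\mathcal K\subset H^{-1}$ with $\mu(\mathcal K^c)\le\dl^2$ on which the maps $\Phi_N:\mathcal K\to C([-\dl,\dl];H^{-1})$ converge uniformly. These maps are continuous. So they are uniformly bounded and have a common modulus of continuity $\varpi$.

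Let $\Omega_N$ be the set of $u$ such that $\Phi_N^{j\dl}u\in\mathcal K$ for all $j\in\Z$ with $j\dl\in I_N(u)$. By \eqref{dom},
\[
\mu(\Omega_N^c)\le\mu(V_N<-R)+(2T\dl^{-1}+1)e^{R+v}\dl^2.
\]
This is arbitrarily small, uniformly in $N$, if we choose $R$ large and then $\dl$ small. For $u\in\Omega_N$, the path $\{\Phi_N^tu:t\in I_N(u)\}$ lies in a bounded subset of $H^{-1}$ which does not depend on $u$ or $N$.

Let $u\in\Omega_N\cap\Omega_{N'}$, $j\ge0$ and $t\in I_N\cap I_{N'}\cap[j\dl,(j+1)\dl]$. Then
\[
\|\Phi_N^tu-\Phi_{N'}^tu\|_{H^{-1}}\le\sup_{\mathcal K}\|\Phi_N-\Phi_{N'}\|_{C([-\dl,\dl];H^{-1})}+\varpi\big(\|\Phi_N^{j\dl}u-\Phi_{N'}^{j\dl}u\|_{H^{-1}}\big).
\]
Negative times are treated in the same way. By induction over the finitely many values of $j$, we conclude that
\begin{align}\label{C1}
\sup_{t\in I_N\cap I_{N'}}\|\Phi_N^tu-\Phi_{N'}^tu\|_{H^{-1}}\longrightarrow0\quad\text{in measure as }N,N'\to\infty .
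\end{align}

\noindent
$\bullet$ {\bf Step 2:} Convergence of the potential energy.

We have
\[
\sup_{t\in I_N}S_{L,N}(\Phi_N^tu)\le S_{L,N}(u)+\int_{I_N}|\LL_NS_{L,N}|(\Phi_N^tu)\,dt.
\]
By \eqref{dom} and Lemma~\ref{LEM:S}, it follows that $\sup_{t\in I_N}|V_N-V_L|(\Phi_N^tu)\to0$ in measure as $L\to\infty$, uniformly in $N\ge L$. Each $V_L$ is Lipschitz on bounded subsets of $H^{-1}$. Together with Step 1, this yields
\begin{align}\label{C2}
\sup_{t\in(I_N\cap I_{N'})\cup\{0\}}\big|V_N(\Phi_N^tu)-V_{N'}(\Phi_{N'}^tu)\big|\longrightarrow0\quad\text{in measure.}
\end{align}

The left-hand side of \eqref{C2} bounds $|v\wedge V^*_{T,N}-v\wedge V^*_{T,N'}|$. To see this, suppose that $I_N\subset I_{N'}$. The claim is clear if $I_N=[-T,T]$. Otherwise, $V_N(\Phi_N^tu)\ge v$ at an endpoint of $I_N$, or at $t=0$ if $I_N$ is empty, and the claim follows again. So $v\wedge V^*_{T,N}$ converges in measure for every $v$, which defines $V_T^*$.

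Now $\mu(V_T^*<v,\ I_N\ne[-T,T])\to0$. By \eqref{C1} and \eqref{C2}, both $\Phi_N^tu$ and $V_N(\Phi_N^tu)$ converge in measure on $\{V_T^*<v\}$, uniformly in $|t|\le T$. We denote the limit of the former by $\Phi^tu$.

\smallskip\noindent
$\bullet$ {\bf Step 3:} Identification of the limit.

Apply Fatou's lemma to \eqref{dom} with $g$ bounded and continuous. It shows that the image under $\Phi^t$ of the restriction of $\mu$ to $\{V_T^*<v,\ V>-R\}$ is at most $e^{R+v}\mu$. In particular, $F(\Phi^tu)$ and $V(\Phi^tu)$ are well defined. Write
\[
F_N(\Phi_N^tu)-F(\Phi^tu)=(F_N-F_L)(\Phi_N^tu)+\big(F_L(\Phi_N^tu)-F_L(\Phi^tu)\big)+(F_L-F)(\Phi^tu).
\]
For fixed $L$, the middle term tends to zero as $N\to\infty$. For large $L$, the other two terms are small in measure in $L^1([-T,T];H^{-1})$, uniformly in $N\ge L$. This follows from \eqref{dom}, its limiting version and Lemma~\ref{LEM:Wick}\,(i). We may therefore pass to the limit in the Duhamel formula, and $\Phi^tu$ solves \eqref{NLS}. The same splitting shows that $V_N(\Phi_N^tu)\to V(\Phi^tu)$ in measure for each $t$. Since $v$ is arbitrary, the proof is complete.
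\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:2}\,\textup{(i), (ii)}]
Pass to a subsequence along which the limits in Proposition~\ref{PROP:flow} hold almost surely. Then \eqref{life} follows from Proposition~\ref{PROP:flux}, Fatou's lemma and the bound $Z_\ld\gtrsim1$.

For \eqref{life2}, let $0<\eta<1$. Up to a set of arbitrarily small measure, finitely many of the sets $\{K-\eta<M\le K\}$, $K\in\eta\Z$, cover the phase space. On each of them, apply \eqref{life} with $T=\exp((1-\frac\eta2)B_\ld)$. It remains to note that $(1-\frac\eta2)e^{-\eta/\pi}\ge1-\eta$.

For (ii), let $g\ge0$ be bounded and continuous on $H^{-1}$. By Fatou's lemma and the invariance of $\Gamma_N$,
\begin{align*}
\int_{\{V_T^*<v_\ld\}}g(\Phi^tu)\,d\Gamma
&\le\liminf_{N\to\infty}\int\big(\ind_{\{V_N\le v_\ld\}}g\big)(\Phi_N^tu)\,d\Gamma_N\\
&=\liminf_{N\to\infty}\int_{\{V_N\le v_\ld\}}g\,d\Gamma_N\le\int_{\{V\le v_\ld\}}g\,d\Gamma .
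\end{align*}
The last step holds because the densities are bounded by $e^{v_\ld}$. Hence $\rho_\ld-(\Phi^t)_*(\ind_{\{V_T^*<v_\ld\}}\rho_\ld)$ is a non-negative measure. Its mass is $\rho_\ld(V_T^*\ge v_\ld)$, which is bounded in \eqref{life}.
\end{proof}

\section{Beyond the barrier: collapse}\label{SEC:5}

It remains to prove Theorem~\ref{THM:2}\,(iii). In this section, constants may also depend on $A$. Put
\[
\kk=(1+\ld^{1/2})\kk_\ld,\qquad\beta=\ld^{3/4}\kk^{1/2},\qquad\Lambda(t)=\frac\beta{1-\beta^2t}.
\]
Define $t_1\in(0,\beta^{-2})$ by $\Lambda(t_1)^2=2A\kk$. Then $t_1\le\kk^{-1+o(1)}$. On $[0,t_1]$ we use the pseudo-conformal blow-up solution, cut off in space as in \cite{BGT}:
\[
\theta(t,x)=\ld^{-1/2}\chi(x)\,\Lambda\,Q(\Lambda x)\exp\Big(-it+\frac{i\Lambda}\beta-\frac{i\beta\Lambda|x|^2}4\Big).
\]
Without the factor $\chi$, this is an exact solution on $\R^2$, since $\Lambda'=\beta\Lambda^2$. We have $\beta\le\Lambda\les\kk^{1/2}$, and the errors due to $\chi$ are $O(\kk^Ce^{-c\beta})$. Hence, on $[0,t_1]$,
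\begin{gather}
\big\|i\partial_t\theta-(1-\Delta)\theta+\ld|\theta|^2\theta\big\|_{L^2}\le1,\qquad
\|\theta\|_{L^2}^2\le m_\ld,\qquad \tfrac\ld2\|\theta\|_{L^4}^4=m_\ld\Lambda^2+o(1),\label{th1}\\
\|\theta\|_{L^\infty}+\|\theta\|_{H^1}\les\ld^{-1/2}\Lambda,\qquad\|\theta\|_{H^2}\les\ld^{-1/2}\Lambda^2 .\label{th2}
\end{gather}
The value of $\beta$ is chosen so that
\begin{align}\label{th3}
\|\theta(0)\|_{H^1}^2\les\ld^{1/2}\kk,\qquad
\int_0^{t_1}\kk^{1/2}\Lambda\,dt=\ld^{-3/4}\log\frac{\Lambda(t_1)}\beta=o(\log\kk).
\end{align}
The first bound makes $\theta(0)$ cheap compared with $B_\ld$. The second will ensure that errors are amplified by at most $\kk^{o(1)}$.

Let $Y$ have law $\mu_\kk$, put $u_0=Y+\theta(0)$, and let $\nu$ be the law of $u_0$. Fix $L\sim\kk^3$.

\begin{proposition}\label{PROP:col}
For small $\ld$ and all $N\ge L$,
\[
\nu\big(V^*_{1,N}\ge Av_\ld,\ |V_N|\le C\ld^{1/2}\kk\big)\ge\tfrac12 .
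\]
\end{proposition}

\begin{proof}
Let $\mathcal E_0$ be the event that $Y\in G_{\kk,N}$ and $\frac{d\nu}{d\mu_\kk}(u_0)\le e^{3v_\ld}$. Since $\|\theta(0)\|_{H_\kk}^2\le2v_\ld$, formula \eqref{CM} and Chebyshev's inequality give $\PP(\mathcal E_0)\ge\frac45$. On $\mathcal E_0$, we apply \eqref{exp1} and \eqref{Lady} to $h=\pi_N\theta(0)$ and use \eqref{th1} and \eqref{th3}. This gives $|V_N(u_0)|\le C\ld^{1/2}\kk\le v_\ld$. It therefore suffices to show that
\[
\mathcal E=\mathcal E_0\cap\{V^*_{1,N}(u_0)<Av_\ld\}
\]
has probability at most $\frac15$.

\smallskip\noindent
$\bullet$ {\bf Step 1:} An $H^1$-bound modulo a good background.

Let $u(t)=\Phi_N^tu_0$, $z(t)=e^{-it(1-\Delta)}Y$ and $G=G_{\kk,N}\cap G_{\kk,L}$. By the invariance of $e^{V_N}d\mu_\kk$ and Lemma~\ref{LEM:Borell}, for $0\le t\le t_1$ and $r\ge0$,
\begin{align*}
\PP\big(\mathcal E,\ d_G(u(t))\ge r\big)
&\le e^{4v_\ld}\int\ind_{\{V_N\le Av_\ld,\ d_G\ge r\}}(\Phi_N^tu)\,e^{V_N(u)}d\mu_\kk(u)\\
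&\le e^{(A+4)v_\ld-r^2}.
\end{align*}
Define
\[
D(t)=1+\Big(d_G(u(t))-\sqrt{(A+4)v_\ld}\Big)_++(1+\log\kk)^{-2}[z(t)]_L .
\]
Since $z(t)$ has law $\mu_\kk$, we obtain $\E[\ind_{\mathcal E}D(t)^3]\les1$. By Markov's inequality, the bound
\begin{align}\label{D1}
D(t_1)^3+\frac1{t_1}\int_0^{t_1}D(t)^3dt\le C
\end{align}
holds on $\mathcal E$, apart from an event of probability at most $\frac15$. We now show that no sample in $\mathcal E$ satisfies \eqref{D1} when $\ld$ is small. Suppose that one does.

For each $t$, write $u(t)=y+h$ with $y\in G$, $h=\pi_Nh$ and
\begin{align}\label{D2}
\|h\|_{H_\kk}=d_G(u(t))\les\ld^{-1/2}\kk^{1/2}+D .
\end{align}
This decomposition is used only pointwise in time. In Lemma~\ref{LEM:exp} we have $s\les\ld^{-1/2}D$. Set
\[
\psi=\pi_L(u-z)=h_L+p,\qquad p=y_L-z_L .
\]
Since $y\in G_{\kk,L}$ and $L^\eps\sim\kk^{0.03}$,
\begin{align}\label{D3}
\|p\|_{L^\infty}\les L^\eps(1+\log\kk)^2D\les\kk^{0.04}D .
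\end{align}

\noindent
$\bullet$ {\bf Step 2:} The equation for the difference.

The function $\psi$ satisfies $i\partial_t\psi=(1-\Delta)\psi-\ld\pi_LF_N(u)$ and $\psi(0)=\theta_L(0)$. From \eqref{exp2}, the embedding $H^{2/3}\subset L^6$ and \eqref{D3}, respectively, we have
\begin{align*}
\big\|\pi_L\big(F_N(u)-|h|^2h\big)\big\|_{L^2}&\les\kk^{0.54}s^2,\\
\big\||h|^2h-|h_L|^2h_L\big\|_{L^2}&\les L^{-1/3}\|h\|_{H^1}^3\les\kk^{1/2}s^3,\\
\big\||h_L|^2h_L-|\psi|^2\psi\big\|_{L^2}&\les\|p\|_{L^\infty}\|h_L\|_{L^4}^2+\|p\|_{L^\infty}^3\les\kk^{0.54}s^2D+\kk^{0.12}D^3 .
\end{align*}
As in the second line, $\||\theta|^2\theta-|\theta_L|^2\theta_L\|_{L^2}\les\ld^{-3/2}\kk^{1/2}$. Together with \eqref{th1}, this shows that $w=\psi-\theta_L$ satisfies $w(0)=0$ and
\begin{align}\label{D4}
i\partial_tw=(1-\Delta)w-\ld\pi_L\big(|\theta_L+w|^2(\theta_L+w)-|\theta_L|^2\theta_L\big)+\mathcal R,\qquad\|\mathcal R\|_{L^2}\les\kk^{3/5}D^3 .
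\end{align}
Also, $\|\theta-\theta_L\|_{L^\infty}\les L^{-1}\|\theta\|_{H^2}\le1$. By \eqref{th2}, we get $\|\theta_L\|_{L^\infty}\les\ld^{-1/2}\Lambda$.

\smallskip\noindent
$\bullet$ {\bf Step 3:} The $L^2$-estimate.

Pointwise, we have
\begin{align*}
\big|\Im\big[\big(|\theta_L+w|^2(\theta_L+w)-|\theta_L|^2\theta_L\big)\bar w\big]\big|
&=\big|\big(|\theta_L+w|^2-|\theta_L|^2\big)\Im(\theta_L\bar w)\big|\\
&\le2|\theta_L|^2|w|^2+|\theta_L||w|^3 .
\end{align*}
We pair \eqref{D4} with $w=\pi_Lw$ and use $\|w\|_{L^3}^3\le\|w\|_{L^2}\|w\|_{L^4}^2$. For almost every $t$, this gives
\begin{align}\label{D5}
\frac d{dt}\|w\|_{L^2}\les\Lambda^2\|w\|_{L^2}+\ld^{1/2}\Lambda\|w\|_{L^4}^2+\kk^{3/5}D^3 .
\end{align}

We have no useful $H^1$-bound on $w$ itself. However, $w=g+p$ with $g=h_L-\theta_L$, and $\|g\|_{H^1}\les\ld^{-1/2}\kk^{1/2}+D$ by \eqref{th2} and \eqref{D2}. The function $\tilde g=(|g|-\|p\|_{L^\infty})_+$ satisfies
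\[
\tilde g\le|w|\le\tilde g+2\|p\|_{L^\infty},\qquad\|\tilde g\|_{H^1}\le\|g\|_{H^1}.
\]
Applying \eqref{Lady} to $\tilde g$ and using \eqref{D3}, we obtain
\begin{align}\label{D6}
\|w\|_{L^4}^2\les\big(\ld^{-1/2}\kk^{1/2}+D\big)\|w\|_{L^2}+\kk^{0.08}D^2 .
\end{align}
Since $\Lambda\les\kk^{1/2}$, the inequality \eqref{D5} becomes
\[
\frac d{dt}\|w\|_{L^2}\les\kk^{1/2}(\Lambda+D)\|w\|_{L^2}+\kk^{3/5}D^3 .
\]
By \eqref{th3} and \eqref{D1}, $\int_0^{t_1}\kk^{1/2}(\Lambda+D)\,dt=o(\log\kk)$. Gronwall's inequality and \eqref{D1} now yield
\[
\|w(t_1)\|_{L^2}\le\kk^{\frac35+o(1)}t_1\le\kk^{-\frac25+o(1)} .
\]

Then \eqref{D6} gives $\|w(t_1)\|_{L^4}\le\kk^{\frac1{20}+o(1)}$. At time $t_1$, we conclude that
\[
\|h-\theta\|_{L^4}\les\|w\|_{L^4}+\|p\|_{L^\infty}+L^{-1/2}\|h-\theta\|_{H^1}\le\kk^{\frac1{20}+o(1)},
\]
whereas $\|\theta(t_1)\|_{L^4}\ge\kk^{1/4}$. By \eqref{exp1} and \eqref{th1},
\[
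V_N(u(t_1))=(1+o(1))\,\tfrac\ld2\|\theta(t_1)\|_{L^4}^4=(2+o(1))Av_\ld .
\]
All the error terms are uniform in $N\ge L$. Since $t_1\le1$, this contradicts the definition of $\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:2}\,\textup{(iii)}]
The measures $\nu$ and $\mu$ are equivalent. By Lemma~\ref{LEM:Wick} and Proposition~\ref{PROP:flow}, we may let $N\to\infty$ in Proposition~\ref{PROP:col}. Thus the set
\[
E=\{V_1^*\ge Av_\ld,\ |V|\le C\ld^{1/2}\kk\}
\]
satisfies $\nu(E)\ge\frac12$. By \eqref{th1} and Lemma~\ref{LEM:sum},
\[
\|\theta(0)\|_{L^2}^2-\ell(\kk)\le K-\pi\log(1+\ld^{1/2})+O(\kk^{-1/2}).
\]
So $q=\theta(0)$ satisfies \eqref{room}. Lemma~\ref{LEM:lower} and \eqref{th3} give
\[
\mu\big(E\cap\{M\le K\}\big)\ge\exp\big(-(1+C\ld^{1/2})B_\ld\big).
\]
On this set, $V\le v_\ld$ and $d\rho_\ld/d\mu\ge\exp(-C\ld^{1/2}B_\ld)$. This proves both bounds in \eqref{sharp}. The final assertion follows by comparing \eqref{sharp} with \eqref{life} for $T=1$.
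\end{proof}

\end{document}
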